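\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\Z}{\mathbf Z}
\newcommand{\PP}{\mathbf P}
\newcommand{\AAA}{\mathbf A}
\newcommand{\OO}{\mathcal O}
\newcommand{\pp}{\mathfrak p}
\newcommand{\qq}{\mathfrak q}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\dv}{div}

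\title{Levels of Surfaces and the Pythagoras Numbers\\ of $\Q(x,y)$ and $\Q(x,y,z)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for every number field $K$ with a real place, the Pythagoras numbers of $K(x,y)$ and $K(x,y,z)$ are $7$ and $8$. Over $\Q$ they were known only to lie in the ranges $6$--$8$ and $7$--$16$. The upper bounds follow from a theorem on levels: in a nonreal field of transcendence degree two over $\Q$, the element $-1$ is a sum of four squares. In particular, the bound $2^{d+1}$ of Colliot-Th\'el\`ene and Jannsen is not optimal in transcendence degree $d=2$. The lower bounds come from an obstruction given by Hilbert reciprocity. For example, the positive polynomial
\[
        3\,(x^2+y^2+6)\bigl((x^2+y^2+6)^2-15\bigr)
\]
is not a sum of six squares in $\Q(x,y)$, although it is a sum of five squares of rational functions over every completion of $\Q$.
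\end{abstract}

\tableofcontents

\section{Introduction}

The \emph{Pythagoras number} $p(F)$ of a field $F$ is the least integer $p$ such that every sum of squares in $F$ is a sum of $p$ squares. For fields of rational functions over $\Q$ or $\R$, computing it is the quantitative form of Hilbert's 17th problem. The classical exact values are few:
\begin{enumerate}
\item $p(\Q)=4$, by Euler and Lagrange;
\item $p(\R(x))=2$, by the fundamental theorem of algebra;
\item $p(\Q(x))=5$, by Pourchet~\cite{Pourchet}; and
\item $p(\R(x,y))=4$, by Hilbert and Cassels--Ellison--Pfister~\cite{CEP}.
\end{enumerate}
This paper determines the next two values over $\Q$. Both are governed by a single cohomology class, the cube of the Kummer class of $-1$. We show that this class vanishes at the generic point of every surface without real points over a number field, and that it survives on a certain conic bundle of dimension three.

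We first recall the known bounds. A field $F$ is \emph{nonreal} if $-1$ is a sum of squares in $F$, and its \emph{level} $s(F)$ is then the least number of squares needed. By a theorem of Pfister, the level is a power of $2$. See~\cite[Ch.~7]{Pfister} and~\cite[Ch.~XI]{Lam} for accounts of both invariants.

For $F$ of transcendence degree one over $\Q$, Colliot-Th\'el\`ene~\cite{CT} proved $p(F)\le7$, Pop~\cite{Pop} proved $p(F)\le6$, and Benoist~\cite{Benoist} obtained the optimal bound $p(F)\le5$. In higher transcendence degree one has the following result.

\begin{theorem}[Colliot-Th\'el\`ene--Jannsen~\cite{CTJ}, Jannsen~\cite{Jannsen}]
If $F$ has transcendence degree $d\ge2$ over $\Q$, then $p(F)\le2^{d+1}$.
\end{theorem}

In the other direction, the theorems of Pourchet and Cassels give $p(\Q(x_1,\dots,x_d))\ge d+4$. Thus,
\[
        6\le p(\Q(x,y))\le8,
        \qquad
        7\le p(\Q(x,y,z))\le16.
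\]
The optimality of the bound $2^{d+1}$ is recorded as open in~\cite[\S1.1]{Benoist}. Our main result is the following.

\begin{theorem}[Seven and eight squares]\label{thm:main}
Let $K$ be a number field with a real place. Then
\[
        p(K(x,y))=7,
        \qquad
        p(K(x,y,z))=8.
\]
\end{theorem}

The upper bounds do not depend on the rationality of $K(x,y)$.

\begin{theorem}[Levels of surfaces]\label{thm:level}
Let $F$ be a field of transcendence degree at most $2$ over $\Q$.
\begin{enumerate}
\item[(i)] If $F$ is nonreal, then $s(F)\le4$.
\item[(ii)] One has $p(F)\le7$ and $p(F(z))\le8$.
\end{enumerate}
\end{theorem}

\begin{remark}
The closest earlier work is that of Jannsen and Sujatha~\cite{JS}, who proved the bound in~(i) for a large class of surfaces and raised questions about the general case~\cite[Remarks~8]{JS}. The bound known for all surfaces was $8$. The value $4$ cannot be lowered, since $\Q(\sqrt{-7})(x,y)$ has level $4$, and (i) fails in transcendence degree three (Corollary~\ref{cor:level8}).
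\end{remark}

The lower bounds in Theorem~\ref{thm:main} come from an explicit construction.

\begin{theorem}[Obstruction to six squares]\label{thm:six}
Let $K$ be a number field with a real place. There is a polynomial of degree $6$ in $K[x,y]$ that is a sum of squares, but is not a sum of six squares in $K(x,y)$.
\end{theorem}

\begin{example}[See also~\S\ref{subsec:examples}]
Over $\Q$ one may take $3u(u^2-15)$, where $u=x^2+y^2+6$. In particular, the lower bound $d+4$, which is exact for $d=0$ and $d=1$, is not exact for any $d\ge2$.
\end{example}

\subsection{Proof strategies}

Write $(a)$ for the Kummer class of $a$ in mod-$2$ Galois cohomology, and put $\beta:=(-1)$. A field has level at most $2$ exactly when $\beta^2=0$, and level at most $4$ exactly when $\beta^3=0$.

\subsubsection{The upper bound}

Let $X$ be a surface over $K$ with no real points, fibered over $\PP^1$ by a Lefschetz pencil. Every real fiber is smooth, because a unique singular point would be real. By a theorem of Witt, $\beta^2$ vanishes at the generic point of each real fiber. The divisors that witness this vanishing form a connected space, so they can be chosen continuously along the circle $\PP^1(\R)$.

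Approximating this choice gives a finite extension $L/K(t)$ over which $\beta^2$ vanishes on the generic fiber of the pencil. The curve with function field $L$ has a real component of degree one over the circle. A function that is negative on that component alone has a norm $c\in K(t)$ that is negative on the whole circle. Corestriction gives $\beta^2(c)=0$ in $K(X)$. We arrange that also $\beta^2(c)=\beta^3$, which proves Theorem~\ref{thm:level}(i). The higher-dimensional Hasse principles of Kato and Jannsen are not needed.

\subsubsection{The lower bound}

Put $t=x^2+y^2$, so that $K(x,y)$ is the function field of a conic over $K(t)$. If $f\in K[t]$ is a sum of six squares in $K(x,y)$, then $\beta^3$ vanishes on a product of two conics over $K(t)$. This yields an identity
\[
        \beta^3=\beta(t)(A)+\beta(-f)(B)+\beta(-tf)(G)
\]
with polynomials $A,B,G\in K[t]$. The real places force the degree of $G$ to be odd. For a suitable cubic $f$, Hilbert reciprocity forces it to be even. The local computations are of the kind used for the Brauer--Manin obstruction on Ch\^atelet surfaces~\cite{Iskovskikh,CTSSD}.

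\subsection{Organization of the paper}

Section~\ref{sec:background} collects the facts we use on symbols, conics and real approximation. Section~\ref{sec:levels} proves Theorem~\ref{thm:level}. Section~\ref{sec:obstruction} proves Theorem~\ref{thm:six}, deduces Theorem~\ref{thm:main}, and gives examples.

\section{Background}\label{sec:background}

All fields have characteristic zero.

\subsection{Symbols and sums of squares}\label{subsec:symbols}

For a field $E$, put $H^q(E):=H^q(E,\Z/2)$. We identify $H^2(E)$ with $\Br(E)[2]$, and write
\[
        [a]:=\beta(a)\in H^2(E)\qquad(a\in E^\times).
\]
Thus $[a]=0$ if and only if $a$ is a sum of two squares. Recall that $(a)(-a)=0$. We use the following standard results.

\begin{enumerate}
\item[(F1)] (Merkurjev--Suslin~\cite[Theorem~12.1]{MS}.) If $\alpha$ is the class of a quaternion algebra, then $\alpha\cdot(c)=0$ if and only if $c$ is a reduced norm of that algebra. In particular, $\beta^3=0$ if and only if $s(E)\le4$.

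\item[(F2)] (Arason~\cite[\S5]{Arason}.) If $C$ is the conic over $E$ with quaternion class $\alpha$, then the kernel of $H^3(E)\to H^3(E(C))$ is $\alpha\cdot H^1(E)$.

\item[(F3)] (Residues~\cite[Part~I, \S\S7--9]{GMS}.) A closed point $P$ of a smooth curve $C/E$ has a residue map $\partial_P\colon H^q(E(C))\to H^{q-1}(\kappa(P))$, which vanishes on $H^q(E)$. If $\theta$ is a product of classes of units at $P$, then $\partial_P(\theta\cdot(h))=v_P(h)\,\theta(P)$. A class in $H^q(E(t))$ with no residues on $\AAA^1_E$ comes from $H^q(E)$.

\item[(F4)] (Number fields~\cite[Ch.~I, \S4]{Milne}.) A class in $H^2(K)$ is determined by its local invariants $\inv_v\in\Z/2$, and these sum to zero. A class in $H^3(K)$ is determined by its restrictions to the real places. For a finite extension $K'/K$ and $b\in K'^\times$, one has $\inv_v[N_{K'/K}\,b]=\sum_{w\mid v}\inv_w[b]$.

\item[(F5)] Let $E$ be a nonarchimedean local field of odd residue characteristic, with normalized valuation $w$. If $-1$ is not a square in $E$, then $[b]=0$ if and only if $w(b)$ is even.
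\end{enumerate}

\subsection{Products of two conics}

The next statement is known; see Peyre~\cite{Peyre}. We include a short proof.

\begin{lemma}\label{lem:conics}
Let $C_1,C_2$ be smooth projective conics over a field $k$, with quaternion classes $\alpha_1,\alpha_2$. Every element of the kernel of $H^3(k)\to H^3(k(C_1\times C_2))$ has the form $\alpha_1\cdot(a)+\alpha_2\cdot(c)$, with $a,c\in k^\times$.
\end{lemma}

\begin{proof}
Let $\theta$ be in the kernel, and put $F=k(C_1)$. By (F2), $\theta_F=\alpha_2\cdot(h)$ for some $h\in F^\times$. Applying (F2) to $C_1$, we see that it suffices to find $c\in k^\times$ with $\theta_F=\alpha_2\cdot(c)$. Let $D$ be the quaternion algebra of class $\alpha_2$. We may assume that $D_F$ is a division algebra, since otherwise $\theta_F=0$.

For each closed point $P\in C_1$, we claim that there is $q_P\in D_F^\times$ with $v_P(\Nrd q_P)=v_P(h)$. If $v_P(h)$ is even, take a power of a uniformizer, with $q_P=1$ when $v_P(h)=0$. If it is odd, then $\partial_P\theta_F=0$ shows that $D$ splits over $\kappa(P)$. The norm form then has a nonsingular zero modulo $P$, so it takes a value of valuation one on $D\otimes\OO_P$. The claim follows by taking a power.

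Let $\mathcal E\subset D_F$ be the sheaf on $C_1$ with stalks $q_P\,(D\otimes\OO_P)$. It is a vector bundle of rank $4$. Left multiplication by $q_P$ has determinant $\Nrd(q_P)^2$, so
\[
        \deg\mathcal E=-2\deg\dv(h)=0.
\]
By Riemann--Roch, $\chi(\mathcal E)=4$, and $\mathcal E$ has a nonzero section $q$. Then $\Nrd q\ne0$ and $\dv(\Nrd q)\ge\dv(h)$. Both divisors have degree zero, so $h=c\cdot\Nrd q$ with $c\in k^\times$. By (F1), $\alpha_2\cdot(h)=\alpha_2\cdot(c)$.
\end{proof}

\subsection{Real points and approximation}

For a scheme $W$ of finite type over $\Q$, we give $W(\R)$ the Euclidean topology. If $W$ is a scheme over a number field $K$, then $W(\R)$ is the disjoint union of the sets $W(K_v)$ over the real places $v$. A closed point is \emph{imaginary} if its residue field has no real embedding. If $W$ is affine and $W(\R)$ is compact, then $\OO(W)$ is dense in the continuous real functions on $W(\R)$, by the Stone--Weierstrass theorem.

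The following is a form of Nash's approximation argument (cf.~\cite[Ch.~8]{BCR}) that keeps track of the field of definition.

\begin{lemma}\label{lem:nash}
Let $U$ be a smooth affine curve over a number field, with $U(\R)$ compact, and let $S$ be a connected component of $U(\R)$. Let $W\to U$ be a smooth affine morphism of pure relative dimension, and let $\sigma\colon S\to W(\R)$ be a continuous section over $S$. Then there are an integral curve $C$ \'etale over $U$, a $U$-morphism $C\to W$, and a connected component $\Gamma$ of $C(\R)$ that maps homeomorphically onto $S$.
\end{lemma}

\begin{proof}
Embed $W$ as a closed subscheme of $\AAA^l_U$. Let $N\subset W\times\AAA^l$ be the orthogonal of the relative tangent bundle $T_{W/U}$ for the standard bilinear form. This is a vector bundle over $W$, and it is smooth of relative dimension $l$ over $U$. Consider the $U$-morphism
\[
        e\colon N\longrightarrow\AAA^l_U,\qquad (w,\nu)\longmapsto w+\nu.
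\]
At a real point of the zero section, its differential along the fibers is the sum map $T\oplus T^\perp\to\R^l$. This is bijective, because the form is positive definite. Thus the open set $N^\circ$ on which $e$ is \'etale contains the compact set $\sigma(S)\times\{0\}$, and $e$ is injective on that compact set. It follows that $e$ maps a neighborhood of it in $N^\circ(\R)$ homeomorphically onto an open neighborhood $\Omega$ of $\sigma(S)$ in $U(\R)\times\R^l$.

By Stone--Weierstrass, there is an algebraic section $\varphi\colon U\to\AAA^l_U$ with $\varphi(S)\subset\Omega$. The pullback $\varphi^*N^\circ$ is \'etale over $U$ and maps to $W$. Its real locus has the continuous section $e^{-1}\circ\varphi$ over $S$. The image $\Gamma$ of this section is compact, connected and open. Take for $C$ the component of $\varphi^*N^\circ$ whose real locus contains $\Gamma$.
\end{proof}

\section{Levels of function fields of surfaces}\label{sec:levels}

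In~\S\ref{subsec:pencil} we split $\beta^2$ continuously along the real fibers of a pencil. In~\S\ref{subsec:norms} we take norms and prove Theorem~\ref{thm:level}(i). Part~(ii) is deduced in~\S\ref{subsec:pyth}.

\subsection{Splitting along a real circle}\label{subsec:pencil}

Let $K$ be a number field with a real place, and let $X$ be a smooth projective geometrically integral surface over $K$ with $X(\R)=\varnothing$. Put $F=K(X)$.

Choose a Lefschetz pencil over $K$~\cite[Exp.~XVII]{SGA7}, and replace $X$ by the blow-up of its base locus. We still have $X(\R)=\varnothing$. We obtain a morphism $X\to\PP^1_K$ whose geometric fibers are connected and have at most one singular point. The singular point of a fiber over a real point would itself be real. Hence, the singular fibers lie over imaginary closed points.

Let $U\subset\PP^1_K$ be the complement of these closed points and of the point $t^2+1=0$. Then $U$ is affine, $U(\R)=\PP^1_K(\R)$, and $X_U\to U$ is a smooth projective family of geometrically connected curves. Let $\gamma$ be their genus. For a finite extension $L/K(t)$, write $F_L$ for the field $F\otimes_{K(t)}L$.

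\begin{proposition}\label{prop:loop}
Let $v$ be a real place of $K$. There are an integral curve $C$ \'etale over $U$, with function field $L$, and a connected component $\Gamma$ of $C(\R)$ such that:
\begin{enumerate}
\item[(i)] $\Gamma$ maps homeomorphically onto the circle $\PP^1(K_v)$;
\item[(ii)] $\beta^2=0$ in $H^2(F_L)$;
\item[(iii)] $L$ contains $\sqrt2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $Q$ be the conic $x_0^2+x_1^2+x_2^2=0$ over $K$, whose class is $\beta^2$. Put $S=\PP^1(K_v)$. For a fiber $X_x$ of the pencil, say that a line bundle on $X_x\times Q$ has \emph{type $m$} if, geometrically, it is of the form $\mathcal L\boxtimes\OO_{\PP^1}(1)$ with $\deg\mathcal L=m$.

\medskip\noindent\emph{The parameter space.}
Fix $x\in S$. The real curve $X_x$ has no real points. By Witt's theorem~\cite{Witt}, $-1$ is therefore a sum of two squares in $\R(X_x)$, so there is a morphism $X_x\to Q_\R$. Its graph is an effective divisor of type $m$, for some $m$. After adding fibers $\{P\}\times Q$, we may assume $m>2\gamma$. We fix this $m$.

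The classes of type $m$ form an open and closed subscheme
\[
        \mathcal P\subset\Pic_{(X_U\times Q)/U},
        \qquad
        \mathcal P\simeq\Pic^m_{X_U/U},
\]
which is smooth and projective over $U$. Let $M$ be the scheme of relative effective divisors of type $m$ on $X_U\times Q$ over $U$. Line bundles of type $m$ have $2(m+1-\gamma)>0$ independent sections and no higher cohomology. The Abel map $M\to\mathcal P$ is therefore, \'etale locally on $\mathcal P$, a projective bundle; see~\cite[\S8.2]{BLR}. Hence, $M\to U$ is smooth and projective, of pure relative dimension.

By Ehresmann's theorem, $M(K_v)\to S$ is a fiber bundle. Its fibers are nonempty, by the choice of $m$.

\medskip\noindent\emph{The real fibers are connected.}
Let $x\in S$. The image $I$ of $M_x(\R)$ in $\mathcal P_x(\R)$ consists of the classes of the line bundles of type $m$ that are defined over $\R$. Two such line bundles differ by the pullback of a real line bundle of degree zero on $X_x$. So $I$ is a coset of the group of classes of real line bundles of degree zero on $X_x$.

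This group is connected (cf.~\cite{GH}). Indeed, all closed points of $X_x$ have degree two, so the group is the union of the images of the continuous maps
\[
        X_x(\C)^{2j}\longrightarrow\Pic^0_{X_x}(\R),
        \qquad
        (P_i,P_i')_{i\le j}\longmapsto
        \sum_{i\le j}\bigl(P_i+\bar P_i-P_i'-\bar P_i'\bigr).
\]
These images are connected and contain $0$. The map $M_x(\R)\to I$ is a surjection of compact spaces whose fibers are real projective spaces. Thus $M_x(\R)$ is connected.

\medskip\noindent\emph{Algebraization.}
A fiber bundle over a circle whose fibers are nonempty connected manifolds has a continuous section. Choose one for $M(K_v)\to S$. Embed $M$ in a projective space over $U$, and remove the quadric $\sum y_i^2=0$. This gives an affine open subscheme $M^\circ$ with the same real points as $M$. The section lifts to
\[
        W:=M^\circ\times_{\Spec\Q}\Spec\Q(\sqrt2).
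\]
Lemma~\ref{lem:nash} gives $C\to W$ and $\Gamma$ satisfying (i) and (iii).

The generic point of $C$ defines an effective divisor of type $m$ on $X_L\times Q$, where $X_L$ is the generic fiber of the pencil extended to $L$. Over the generic point of $X_L$, it restricts to an effective divisor of degree one on $Q_{F_L}$. So $Q(F_L)\ne\varnothing$, which proves~(ii).
\end{proof}

\subsection{Norms of negative sign}\label{subsec:norms}

We keep the notation of~\S\ref{subsec:pencil}. Signs of rational functions are understood away from a finite set of points.

\begin{proposition}\label{prop:norm}
Let $v$ be a real place of $K$. There is $c_v\in K(t)^\times$ such that:
\begin{enumerate}
\item[(i)] $c_v$ is negative on $\PP^1(K_v)$, and positive on $\PP^1(K_{v'})$ for all real places $v'\ne v$;
\item[(ii)] $\beta^2(c_v)=0$ in $H^3(F)$;
\item[(iii)] the class $\beta^2(c_v)\in H^3(K(t))$ has no residues.
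\end{enumerate}
\end{proposition}

\begin{proof}
Take $C$, $L$ and $\Gamma$ as in Proposition~\ref{prop:loop}, and let $\bar C$ be the smooth projective model of $C$. The circle $\Gamma$ is a connected component of $\bar C(\R)$. Removing one imaginary closed point from $\bar C$ gives an affine curve $C'$ with $C'(\R)=\bar C(\R)$. By Stone--Weierstrass, there is $a\in\OO(C')$ that is strictly negative on $\Gamma$ and strictly positive on all other components of $\bar C(\R)$. Put
\[
        c_v:=N_{L/K(t)}(a).
\]

At a general real point of $\PP^1_K$, the sign of $c_v$ is the product of the signs of $a$ at the real points above it. Exactly one of these lies on $\Gamma$ if the point belongs to $\PP^1(K_v)$, and none does otherwise. This proves~(i).

For (ii), note that $c_v=N_{F_L/F}(a)$. The projection formula gives
\[
        \beta^2(c_v)=\operatorname{cores}_{F_L/F}\bigl(\beta^2(a)\bigr)=0
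        \quad\text{in }H^3(F).
\]

Finally, let $P'\in\bar C$ be a zero or pole of $a$. The number field $\kappa(P')$ is totally imaginary. It contains $\sqrt2$, so all its local degrees over $\Q_2$ are even. As $\beta^2\in\Br(\Q)$ is ramified only at $2$ and $\infty$, it vanishes over $\kappa(P')$. If $c_v$ has odd order at a closed point $P\in\PP^1_K$, then some such $P'$ lies above $P$ with $[\kappa(P'):\kappa(P)]$ odd. Hence, $\beta^2=0$ over $\kappa(P)$. This proves~(iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:level}(i)]
We may assume that $F$ is finitely generated. Adjoining a variable does not change the level, so we may also assume that $F$ has transcendence degree $2$. Let $K$ be the algebraic closure of $\Q$ in $F$. If $K$ has no real place, then $\beta^3=0$ over $K$ by (F4), and we are done.

Otherwise write $F=K(X)$, with $X$ a smooth projective geometrically integral surface. A real point of $X$ would give a Zariski dense set of real points, which is impossible since $-1$ is a sum of squares in $F$. So the preceding discussion applies. Let $c$ be the product of the functions $c_v$ over all real places $v$.

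The class $\beta^2(c)\in H^3(K(t))$ has no residues, so it comes from $H^3(K)$ by (F3). It therefore equals $\beta^2(c(t_0))$ for a general $t_0\in K$. The element $c(t_0)$ is negative at every real place, so (F4) gives $\beta^2(c)=\beta^3$. On the other hand, $\beta^2(c)$ vanishes in $H^3(F)$. Thus $s(F)\le4$, by (F1).
\end{proof}

\subsection{From levels to Pythagoras numbers}\label{subsec:pyth}

The passage from (i) to (ii) follows classical arguments of Pfister and Milnor; see~\cite[Ch.~XI, \S5]{Lam}.

\begin{proof}[Proof of Theorem~\ref{thm:level}(ii)]
If $F$ is nonreal, then $s(F)\le4$. Since every element is a difference of two squares, $p(F)$ and $p(F(z))$ are then at most $5$. Assume now that $F$ is real.

Let $f\in F^\times$ be a sum of squares. The quadratic extension $F(\sqrt{-f})$ is nonreal, so by (i) we can write $-1=\sum_{i=1}^4(a_i+b_i\sqrt{-f})^2$ with $a_i,b_i\in F$. With $b:=\sum b_i^2$, this says that
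\[
        fb=1+\sum a_i^2,\qquad\sum a_ib_i=0.
\]
In particular, $b\ne0$. By Euler's identity, $b\sum a_i^2$ is the sum of $(\sum a_ib_i)^2=0$ and three other squares. So $fb^2=b+b\sum a_i^2$ is a sum of seven squares.

Next let $f\in F(z)^\times$ be a sum of squares, and consider the Pfister form $\psi:=8\times\langle1,-f\rangle$. A closed point of $\AAA^1_F$ at which $f$ has odd order has nonreal residue field. By (i), the Witt ring of that field is killed by $8$. Hence, all second residues of $\psi$ vanish. By Milnor's exact sequence~\cite[IX.3.1]{Lam}, $\psi$ is Witt equivalent to $8\times\langle1,-f(z_0)\rangle$ for a general $z_0\in F$. This form is hyperbolic, because $f(z_0)$ is a sum of seven squares. So $\psi$ is hyperbolic, and $f$ is a sum of eight squares.
\end{proof}

\section{A reciprocity obstruction to six squares}\label{sec:obstruction}

Throughout this section, $K$ is a number field with a real place. We construct the polynomial in~\S\ref{subsec:polynomial}, compute its local symbols in~\S\ref{subsec:local}, and prove Theorem~\ref{thm:six} in~\S\ref{subsec:global}.

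\subsection{The polynomial}\label{subsec:polynomial}

\begin{lemma}\label{lem:data}
There are a finite place $\pp\nmid2$ of $K$ and elements $\mu,n,r\in K^\times$ such that:
\begin{enumerate}
\item[(i)] $-1$ is not a square in $K_\pp$, and $v_\pp(\mu)=v_\pp(n)=1\le v_\pp(r)$;
\item[(ii)] $\mu$, $r$ and $r^2+n$ are totally positive;
\item[(iii)] at each finite place $v\ne\pp$, either one of $-1$ and $n$ is a square in $K_v$, or $v\nmid2$ and $\mu$ and $n$ are units at $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\pp\nmid2$ inert in $K(\sqrt{-1})$, and a totally positive $\mu\in\OO_K$ with $v_\pp(\mu)=1$. Let $\Sigma$ be the set of places other than $\pp$ that divide $2\mu$. Fix a real place $\infty_1$.

By weak approximation, choose $n_0\in K^\times$ that has valuation one at $\pp$, is the square of a unit at each place of $\Sigma$, is negative at $\infty_1$, and is positive at the other real places. Write $n_0\OO_K=\pp\mathfrak a$. By Dirichlet's theorem for ray class groups, there is a prime $\qq\notin\Sigma\cup\{\pp\}$ of the form $\qq=\lambda\mathfrak a$, where $\lambda$ is totally positive and is a square at each place of $\Sigma$.

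Put $n=\lambda n_0$, so that $n\OO_K=\pp\qq$. The class $[n]$ is ramified at $\pp$ and at $\infty_1$, and nowhere else except possibly at $\qq$. By reciprocity it is unramified at $\qq$. By (F5), $-1$ is then a square in $K_\qq$. This gives~(iii). Take for $r$ a large positive rational integer divisible by $\pp$.
\end{proof}

Fix such data, and define polynomials in $K[t]$ by
\begin{equation}\label{eq:f}
        u:=t+r,\qquad g:=u^2+n,\qquad f:=\mu\,u\,g.
\end{equation}
The polynomial $g$ is irreducible, since $v_\pp(n)=1$. The coefficients of $f$ are totally positive, so $f(x^2+y^2)$ is a sum of squares in $K[x,y]$. We will show that it is not a sum of six squares in $K(x,y)$.

\subsection{Local symbols}\label{subsec:local}

\begin{lemma}\label{lem:local}
Let $v$ be a finite place of $K$, and let $E/K_v$ be a finite extension. Let $t\in E$, and denote the values at $t$ of the polynomials~\eqref{eq:f} again by $u,g,f$. Assume that $g\ne0$.
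\begin{enumerate}
\item[(a)] Suppose that $v\ne\pp$. If $u=0$ or $[-f]=0$, then $[g]=0$.
\item[(b)] Suppose that $v=\pp$. If $tu=0$ or $[-tf]=0$, then $[g]=[n]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both statements are trivial if $-1$ is a square in $E$, so assume that it is not. Let $w$ be the normalized valuation of $E$.

(a) If $n$ is a square in $K_v$, then $g=u^2+n$ is a sum of two squares. Otherwise $v\nmid2$, and $\mu$ and $n$ are units. Suppose that $w(g)$ is odd. Then $u$ is a unit, because $w(g)=0$ when $w(u)>0$, and $w(g)=2w(u)$ when $w(u)<0$. So $u\ne0$ and $w(f)=w(g)$ is odd, contrary to the hypothesis, by (F5). Hence $w(g)$ is even and $[g]=0$.

(b) Put $e:=w(n)=w(\mu)\le w(r)$. By (F5), we must show that $w(g)\equiv e\pmod2$. If $2w(u)>e$, then $w(g)=e$. This covers the cases $u=0$ and $t=0$. Otherwise $w(u)<w(r)$, so $w(t)=w(u)$. The even integer $w(tf)$ then equals $e+2w(u)+w(g)$.
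\end{proof}

\subsection{The global argument}\label{subsec:global}

\begin{proposition}\label{prop:obstruction}
There are no $a,c\in K(t)^\times$ such that
\begin{equation}\label{eq:two}
        \beta^3=\beta(t)(a)+\beta(-f)(c)
        \quad\text{in }H^3(K(t)).
\end{equation}
\end{proposition}

\begin{proof}
Suppose that~\eqref{eq:two} holds. We identify closed points of $\AAA^1_K$ with monic irreducible polynomials, and write $P_g$ for the point defined by $g$.

\medskip\noindent\emph{Separating the residues.}
Since $(-tf)(tf)=0$ and $(-f)(f)=0$, the substitutions
\[
        (a,c)\mapsto(tfa,\ tfc),\qquad (a,c)\mapsto(a,\ fc)
\]
preserve~\eqref{eq:two}. Using them, and removing squares, we may assume that $a$ and $c$ are squarefree polynomials prime to $g$.

Let $G$ be the product of the following monic irreducible polynomials: those that divide both $a$ and $c$ but not $tf$; the polynomial $t$, if $t\mid c$; and the polynomial $u$, if $u\mid a$. Let $A$ and $B$ be squarefree polynomials in the square classes of $aG$ and $cG$. Then
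\begin{equation}\label{eq:three}
        \beta^3=\beta(t)(A)+\beta(-f)(B)+\beta(-tf)(G).
\end{equation}
By construction, $u\nmid A$, $t\nmid B$ and $g\nmid ABG$. Moreover, a closed point not dividing $tf$ divides at most one of $A$, $B$ and $G$. Taking residues of~\eqref{eq:three}, we obtain the following relations in $H^2(\kappa(P))$:
\begin{align}
        [t(P)]&=0 &&\text{if }P\mid A,\ P\ne t,\label{eq:A}\\
        [-f(P)]&=0 &&\text{if }P\mid B,\ P\ne u,\label{eq:B}\\
        [-t(P)f(P)]&=0 &&\text{if }P\mid G,\ P\ne t,u,\label{eq:G}\\
        [B(P)G(P)]&=0 &&\text{if }P=P_g.\label{eq:Pg}
\end{align}

For a polynomial $H\in K[t]$ prime to $g$, put $R(H):=N_{\kappa(P_g)/K}\bigl(H(P_g)\bigr)$. This is the resultant of $g$ and $H$. Since $g$ is monic of degree two, the symmetry of the resultant gives, for squarefree $H$,
\begin{equation}\label{eq:res}
        R(H)\equiv\prod_{P\mid H}N_{\kappa(P)/K}\bigl(g(P)\bigr)
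        \pmod{K^{\times2}}.
\end{equation}
The corestriction of~\eqref{eq:Pg} is
\begin{equation}\label{eq:RBG}
        [R(B)]=[R(G)]\quad\text{in }H^2(K).
\end{equation}

\medskip\noindent\emph{The real places.}
Fix a real place, and regard all polynomials as functions on $\R$. We claim that
\begin{equation}\label{eq:real}
        \deg G\text{ is odd},\qquad R(B)>0.
\end{equation}
Specialize~\eqref{eq:three} at a real number that is not a root of $tfABG$. In $H^3(\R)=\Z/2$, it says that an odd number of the following three conditions hold:
\[
        (\mathrm I)\ \ t<0\text{ and }A<0,\qquad
        (\mathrm{II})\ \ f>0\text{ and }B<0,\qquad
        (\mathrm{III})\ \ tf>0\text{ and }G<0.
\]
The polynomial $f$ is positive on an interval $(-\varepsilon,\infty)$ with $\varepsilon>0$. By~\eqref{eq:A}, \eqref{eq:B} and~\eqref{eq:G}, the polynomial $A$ has no root with $t<0$, the polynomial $B$ has no root with $f>0$, and $G$ has no root with $t>0$.

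Since $G$ is monic, it is positive for $t>0$. So (II) holds there, and $B<0$ on the whole of $(-\varepsilon,\infty)$. On $(-\varepsilon,0)$, condition (II) holds and (III) fails, so (I) fails. Hence, $A>0$ for all $t<0$. It follows that, for $t<0$ outside a finite set,
\[
        f>0\ \Longrightarrow\ B<0,
        \qquad\qquad
        f<0\ \Longrightarrow\ G<0.
\]
The cubic $f$ is negative near $-\infty$. So $G$ is negative there, and $\deg G$ is odd.

If the two roots of $g$ are not real, then $R(B)>0$, because it is a norm from $\C$. If they are real, then they are negative simple roots of $f$. Each is then an endpoint of an interval on which $t<0$ and $f>0$. So $B$, which is prime to $g$, is negative at both roots, and again $R(B)>0$. This proves~\eqref{eq:real}.

\medskip\noindent\emph{The finite places.}
Let $v\ne\pp$ be a finite place. By~\eqref{eq:res}, (F4), \eqref{eq:B} and Lemma~\ref{lem:local}(a),
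\[
        \inv_v[R(B)]=\sum_{P\mid B}\ \sum_{w\mid v}\inv_w[g(P)]=0,
\]
where $w$ runs over places of $\kappa(P)$. By~\eqref{eq:real}, the invariants of $[R(B)]$ at the real places also vanish. Reciprocity gives $\inv_\pp[R(B)]=0$.

On the other hand, \eqref{eq:res}, \eqref{eq:G} and Lemma~\ref{lem:local}(b) give
\[
        \inv_\pp[R(G)]
        =\sum_{P\mid G}\ \sum_{w\mid\pp}\inv_w[n]
        =\deg G\cdot\inv_\pp[n].
\]
This is nonzero, since $\deg G$ is odd and $\inv_\pp[n]\ne0$ by Lemma~\ref{lem:data}(i) and (F5). We have contradicted~\eqref{eq:RBG}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:six}]
Put $k=K(t)$. Let $C_1$ and $C_2$ be the conics over $k$ with affine equations
\[
        x^2+y^2=t,\qquad \xi^2+\eta^2=-f(t).
\]
Their classes are $\beta(t)$ and $\beta(-f)$, and $k(C_1)=K(x,y)$. By Lemma~\ref{lem:conics} and Proposition~\ref{prop:obstruction},
\begin{equation}\label{eq:nonzero}
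        \beta^3\ne0\quad\text{in }H^3\bigl(k(C_1\times C_2)\bigr).
\end{equation}
Suppose that $f(x^2+y^2)$ were a sum of six squares in $K(x,y)$. The equation $\xi^2+\eta^2+f=0$ would then express $-1$ as a sum of seven squares in $k(C_1\times C_2)$. The level is a power of $2$, so it would be at most $4$. This contradicts~\eqref{eq:nonzero}.
\end{proof}

\subsection{Specializations and examples}\label{subsec:examples}

\subsubsection{Rational function fields}

We use Cassels' theorem~\cite[IX.2.3]{Lam}: if $E$ is a real field and $h\in E$ is not a sum of $m$ squares, then $h+z^2$ is not a sum of $m+1$ squares in $E(z)$. Applying it repeatedly to the polynomial of Theorem~\ref{thm:six} gives the following bound.

\begin{corollary}\label{cor:lower}
For every $d\ge2$, one has $p(K(x_1,\dots,x_d))\ge d+5$.
\end{corollary}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The lower bounds are the cases $d=2$ and $d=3$ of Corollary~\ref{cor:lower}. The upper bounds are Theorem~\ref{thm:level}(ii), applied to $F=K(x,y)$.
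\end{proof}

\subsubsection{The field of rational numbers}

\begin{example}
For $K=\Q$, the conditions of Lemma~\ref{lem:data} hold with
\[
        \pp=3,\qquad\mu=3,\qquad n=-15,\qquad r=6.
\]
Indeed, $-15$ is a square in $\Q_2$, $-1$ is a square in $\Q_5$, and $r^2+n=21$. Hence,
\[
        h=3\,(x^2+y^2+6)\bigl((x^2+y^2+6)^2-15\bigr)
\]
needs exactly seven squares in $\Q(x,y)$, and $h+z^2$ needs exactly eight squares in $\Q(x,y,z)$. The obstruction is global. The polynomial $h$ is a sum of four squares in $\R(x,y)$, and it is a sum of five squares in each $\Q_\ell(x,y)$, since $s(\Q_\ell)\le4$.
\end{example}

\subsubsection{Threefolds of level eight}

\begin{corollary}\label{cor:level8}
The function field of the threefold $\xi^2+\eta^2+f(x^2+y^2)=0$ over $K$ has level $8$. This threefold becomes rational over $K(\sqrt{-1})$.
\end{corollary}

\begin{proof}
The field is $k(C_1\times C_2)$, so its level is at least $8$ by~\eqref{eq:nonzero}. By Theorem~\ref{thm:level}(ii), $f(x^2+y^2)$ is a sum of seven squares in $K(x,y)$, so the level is at most $8$. Over $K(\sqrt{-1})$, the equation is linear in $\xi+\sqrt{-1}\,\eta$.
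\end{proof}

\end{document}
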